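\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\newcommand\Hom{\operatorname{Hom}}
\newcommand\Ext{\operatorname{Ext}}
\newcommand\End{\operatorname{End}}
\newcommand\Aut{\operatorname{Aut}}
\newcommand\rk{\operatorname{rk}}
\newcommand\Pic{\operatorname{Pic}}
\newcommand\GL{\mathrm{GL}}
\newcommand\PGL{\mathrm{PGL}}
\newcommand\sHom{\mathcal Hom}
\newcommand\sEnd{\mathcal End}
\newcommand\E{\mathcal E}
\newcommand\Bun{\mathfrak B}
\newcommand\Fq{\mathbf F_q}
\renewcommand\theenumi{(\roman{enumi})}
\renewcommand\labelenumi{\theenumi}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}
\title{Hall numbers and the compactness of Hecke operators over a local field}
\author{Claude}
\date{Autonomous unpublished manuscript}
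\maketitle

\begin{abstract}
Etingof, Frenkel and Kazhdan conjectured that the Hecke operators of a curve over a local field are compact. Braverman and Kazhdan conjectured that Schwartz half-densities on the stack of bundles are square-integrable. We prove both statements for vector bundles of any rank invertible in the field, taken modulo line bundles, on a marked hyperbolic curve with good reduction over a non-archimedean field. The proofs count extensions of coherent sheaves on the special fibre.
\end{abstract}
\begingroup\small
\begin{center}\bfseries R\'esum\'e\end{center}
\begin{quotation}
Nous d\'emontrons la compacit\'e des op\'erateurs de Hecke et l'int\'egrabilit\'e du carr\'e des demi-densit\'es de Schwartz pour les fibr\'es vectoriels de rang inversible, pris modulo les fibr\'es en droites, sur une courbe hyperbolique marqu\'ee ayant bonne r\'eduction sur un corps local non archim\'edien. Les preuves reposent sur le d\'enombrement d'extensions de faisceaux coh\'erents sur la fibre sp\'eciale.
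\end{quotation}
\endgroup

\section*{Introduction}
Functions on the set of vector bundles on a curve over a finite field form part of the Hall algebra of coherent sheaves, and torsion sheaves act on them as Hecke operators~\cite{Kapranov}. For the projective line, Baumann and Kassel~\cite{BaKa} showed that this structure can be computed without automorphic input, by counting short exact sequences and keeping track of the Euler form.

Over a local field, stable bundles form an analytic manifold, and Hecke operators become singular integral operators on half-densities (see \cite{BK} for a survey and \cite{Kontsevich} for an early example). Etingof, Frenkel and Kazhdan~\cite{EFK1} based their analytic Langlands correspondence on the conjecture that these operators extend to commuting compact normal operators on the space of square-integrable half-densities. They proved it for parabolic $\PGL_2$-bundles on the projective line~\cite{EFK2}. In the non-archimedean case, Braverman and Kazhdan~\cite{BK} conjectured that the Schwartz half-densities of the stack of bundles are square-integrable and supply the eigenvectors. Kazhdan and Polishchuk~\cite{KP} obtained square-integrability, again for $\PGL_2$ on the projective line. As far as we know, even the boundedness of the Hecke operators was open in genus at least two, and also in rank at least three.

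We prove these statements in every genus and every rank $n$, for marked curves with good reduction over a non-archimedean field in which $n\neq0$. Schwartz half-densities are square-integrable, the Hecke operators are bounded, and modulo line bundles they are compact and have an orthonormal basis of Schwartz eigenvectors (Theorem~\ref{th:main}). The parts of the conjectures that we do not reach are listed in Section~\ref{ss:remarks}.

The method is direct counting on the special fibre, with one Hall number generalizing a coefficient of~\cite{BaKa}. A bundle over the local field has infinitely many integral models. Passing from one model to a neighbouring one exchanges the subobject $A$ and the quotient $B$ of an extension, as in Langton's semistable reduction~\cite{Langton}. If $A$ is very destabilizing, the Hall product of $A$ and $B$ consists of a multiple of the split extension and of less degenerate terms. Once the Jacobian is taken into account, the coefficient of the split term is $q^{(\langle A,B\rangle+\langle B,A\rangle)/2}$, which is less than $1$ on a hyperbolic curve. Summing a geometric series then removes all very unstable models. The same exponent governs square-integrability.

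Section~\ref{se:Hall} contains the Hall numbers that we need. In Section~\ref{se:Hecke} we recall how half-densities and Hecke operators are expressed through integral models. Section~\ref{se:models} proves the two main estimates. In Section~\ref{se:spectrum} we combine them with a smoothing property of iterated Hecke modifications.

\section{Hall numbers of parabolic sheaves}\label{se:Hall}
\subsection{Initial data}
Let $K$ be a non-archimedean local field, with ring of integers $O$, uniformizer $t$ and residue field $\Fq$. Put $O_k=O/t^k$. We fix an integer $n\geq2$ and a smooth projective curve $C$ over $O$, with geometrically connected fibres of genus $g$ and with at least one section. We also fix pairwise disjoint sections $p_1,\ldots,p_m$ ($m\geq0$), with sum $S$, and assume that
\[
\delta=2g-2+m>0.
\]
A bar denotes reduction modulo $t$, and a subscript $k$ reduction modulo $t^k$.

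Let $\mathcal A\subseteq M_n(\mathcal O_C)$ be the algebra of matrices that are upper triangular along $S$. On $C$ or any base change of it, a \textit{sheaf} will mean a coherent $\mathcal A$-module, and a \textit{bundle} a sheaf locally isomorphic to $\mathcal A$. A bundle amounts to a vector bundle of rank $n$, called the underlying vector bundle, with a full flag at each $p_j$. If $m=0$, we recover ordinary coherent sheaves by Morita equivalence.

Over a field, sheaves form an abelian category with finite-dimensional $\Hom$ and $\Ext^1$ and no higher $\Ext$. A torsion-free sheaf $A$ amounts to a vector bundle, of rank denoted by $\rk A$, with a flag at each $p_j$ whose successive quotients have arbitrary dimensions $a_{j1},\ldots,a_{jn}\geq0$. For such a sheaf, $\Ext^i(A,B)=H^i(\sHom(A,B))$.

\subsection{The Euler form}
We write $\langle A,B\rangle=\dim\Hom(A,B)-\dim\Ext^1(A,B)$.

\begin{lemma}\label{le:Euler}
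Let $E$ be a bundle over a field and let $A\subset E$ be a subsheaf with $0<\rk A<n$. Then $\langle A,E/A\rangle+\langle E/A,A\rangle\leq-\delta$.
\end{lemma}
\begin{proof}
Let $A$ and $B$ be torsion-free, with flag dimensions $a_{ji}$ and $b_{ji}$. At $p_j$, preserving the flags imposes a total of $\sum_{i\neq i'}a_{ji}b_{ji'}$ conditions on $\sHom(A,B)$ and $\sHom(B,A)$. The Riemann--Roch formula therefore gives
\[
\langle A,B\rangle+\langle B,A\rangle=-\delta\,\rk A\,\rk B+\sum_{j,i}a_{ji}b_{ji}.
\]
All flag dimensions of $E$ equal $1$. By biadditivity, the quantity in the lemma is $-\delta\,\rk A\,(n-\rk A)+\sum a_{ji}(1-a_{ji})$, and the last sum is non-positive.
\end{proof}

\subsection{Extensions and deformations}
\begin{proposition}\label{pr:Hall}
Let $A$ and $B$ be sheaves on $\bar C$ such that $\Hom(A,B)=\Ext^1(B,A)=0$.
\begin{enumerate}
\item The only subsheaf of $A\oplus B$ isomorphic to $A$ is $A$.
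\item If $0\to B\to E'\to A\to0$ is not split, then $\dim\End E'<\dim\End(A\oplus B)$.
\item Exactly $q^{\langle B,A\rangle}$ subsheaves of $A\oplus B$ are isomorphic to $B$ and have quotient isomorphic to $A$.
\end{enumerate}
\end{proposition}
\begin{proof}
(i) Such a subsheaf maps to zero in $B$, and an injective endomorphism of $A$ is bijective.

(ii) We have $\dim\End E'\leq\dim\Hom(A,E')+\dim\Hom(B,E')$. Each term is at most its value for $A\oplus B$. The first is strictly smaller, because the identity of $A$ does not lift.

(iii) By (ii), the corresponding sequence splits, and by (i) the image of a splitting is $A$. The subsheaves in question are thus the graphs of the morphisms $B\to A$.
\end{proof}

For $A=\mathcal O(a)$ and $B=\mathcal O(b)$ on the projective line, with $a>b$, Assertion~(iii) is the coefficient $q^{a-b+1}$ found in Section~3.1 of~\cite{BaKa}.

Riedtmann's formula (\cite{Riedtmann}; see also Section~1.3 of~\cite{BaKa}) says that the weighted number of extensions of two objects depends only on the Euler form. We need its analogue for deformations. In a \textit{weighted number}, each isomorphism class counts for the inverse of the order of its automorphism group. For a graded sheaf $G=\bigoplus_cG_c$ on $\bar C$, put
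\[
\chi_w=\chi_w(G)=\sum_c\langle G_c,G_{c-w}\rangle,
\]
and let $\Aut G$ be the group of graded automorphisms.

\begin{lemma}\label{le:deform}
Let $R$ be a finite graded local $O$-algebra with residue field $\Fq$, whose maximal ideal has graded composition factors of degrees $w_1,\ldots,w_h$. The weighted number of graded $R$-flat sheaves on $C_R$ with closed fibre isomorphic to $G$ is $q^{-\chi_{w_1}-\cdots-\chi_{w_h}}/|\Aut G|$.
\end{lemma}
\begin{proof}
We use induction on $h$. Let $I\simeq\Fq$ be a minimal graded ideal, of degree $w$, and consider a graded flat sheaf over $R/I$. By the obstruction theory of flat modules \cite{Illusie,Lowen}, the obstruction to lifting it, the differences between lifts, and the automorphisms of a lift lie in the degree zero part of $\Ext^i(G,G\otimes I)$, for $i=2,1,0$ respectively. Since $\Ext^2$ vanishes, the weighted number is multiplied by $q^{-\chi_w}$.
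\end{proof}

\section{Half-densities and Hecke operators}\label{se:Hecke}
The formalism of this section comes from \cite{BD,BK,BKPW,EFK1}. We include the arguments in the form in which they will be used.

\subsection{Models and measures}\label{ss:measures}
The stack $\Bun$ of bundles is smooth over $O$ of relative dimension $D=-\langle E,E\rangle$, where $E$ is any bundle, and is irreducible in each degree. It is an increasing union of open substacks $[Y/\GL_\nu]$, where $Y$ is a smooth $O$-scheme of finite type, called a \textit{chart}. We identify bundles that differ by a power of a fixed line bundle of degree one, so that only $n$ degrees remain.

Let $\Omega$ be the set of isomorphism classes of bundles on $C$, topologized by the quotients $Y(O)/\GL_\nu(O)$. For a bundle $E$ on $\bar C$, the set $\Omega(E)$ of those $\E$ with $\bar\E\simeq E$ is compact and open. A function on $\Omega$ has \textit{level} $k\geq1$ if it depends only on the isomorphism class of $\E_k$. We write $\mathcal C(\Omega)$ for the space of continuous functions with compact support. The Weil measures of the charts, divided by the volume of $\GL_\nu(O)$, define a measure $\mu$ on $\Omega$ with
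\begin{equation}\label{eq:mu}
\mu\{\E'\mid\E'_k\simeq\E_k\}=q^{-kD}/|\Aut\E_k|.
\end{equation}

A bundle $E$ over a field is \textit{stable} if, over the algebraic closure, $\langle A,E/A\rangle>\langle E/A,A\rangle$ for every proper non-zero saturated subsheaf $A$. This is parabolic stability for equally spaced weights. The stack of pairs $(E,A)$ with given numerical invariants has dimension $D+\langle A,E/A\rangle$. If it dominates a component of $\Bun$, then $\langle A,E/A\rangle\geq0$, so $\langle E/A,A\rangle<0$ by Lemma~\ref{le:Euler}. Hence a general bundle is stable.

Let $X$ be the set of isomorphism classes of stable bundles on $C_K$. It is open in the manifold of $K$-points of the smooth moduli variety. Let $\mathcal H$ be the Hilbert space of square-integrable half-densities on $X$.

A \textit{model} of $E\in X$ is a bundle $\E$ on $C$ with generic fibre $E$. Models exist because $C$ is a regular surface. Since $\Aut E=K^\times$, isomorphism classes of models are lattices in $E$ up to scaling. A model defines an integral structure on the determinant of the tangent space $H^1(\sEnd E)$, through the perfect complex $R\Gamma(\sEnd\E)$, and therefore a density at $E$. Let $|\omega_\E|$ be this density divided by $1-q^{-1}$. For measurable $F\geq0$ on $\Omega$,
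\begin{equation}\label{eq:change}
\int_\Omega F\,d\mu=\int_{E\in X}\ \sum_{\E\text{ model of }E}F(\E)\,|\omega_\E|.
\end{equation}
Indeed, the non-stable locus has measure zero in a chart $Y$. The stable locus of $Y(K)$ is a principal $\PGL_\nu(K)$-bundle over an open subset of $X$, and each fibre meets $Y(O)$ in one $\PGL_\nu(O)$-orbit per model lying in the chart. Thus (\ref{eq:change}) is Fubini's theorem.

For a function $F$ on $\Omega$ and a half-density $f$ on $X$, put
\[
(PF)(E)=\sum_{\E\text{ model of }E}F(\E)\,|\omega_\E|^{1/2},\qquad
f^\flat(\E)=f(\E_K)/|\omega_\E|^{1/2}.
\]
When $F$ and $f$ are non-negative, (\ref{eq:change}) gives
\begin{equation}\label{eq:dual}
\int_X(PF)\,f=\int_\Omega F\,f^\flat\,d\mu.
\end{equation}

\subsection{Modifications along the special fibre}
Let $\E'$ be a bundle on $C$, and let $B\subset\bar\E'$ be a subsheaf with torsion-free quotient $A$. The inverse image $\E=\E'[B]$ of $B$ in $\E'$ is a bundle with the same generic fibre. It comes with an exact sequence $0\to A\to\bar\E\to B\to0$, and $\E[A]=t\E'$.

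\begin{lemma}\label{le:modif}
\begin{enumerate}
\item If the generic fibre is stable, then $|\omega_\E|=q^{\langle A,B\rangle-\langle B,A\rangle}|\omega_{\E'}|$.
\item If $\Ext^1(B,A)=0$, then the isomorphism class of $\E_k$ depends only on that of the pair $(\E'_k,B)$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) Put $\mathcal N=\sEnd\E\cap\sEnd\E'$. Then $\sEnd\E/\mathcal N\simeq\sHom(A,B)$ and $\sEnd\E'/\mathcal N\simeq\sHom(B,A)$. Up to a common constant, the lattice defined by $R\Gamma(\mathcal N)$ thus has volume $q^{\langle A,B\rangle}$ for $|\omega_\E|$ and volume $q^{\langle B,A\rangle}$ for $|\omega_{\E'}|$.

(ii) Let $\theta$ be an isomorphism from $(\E'_k,B)$ to a second such pair. Its local lifts modulo $t^{k+1}$ form a torsor under $\sEnd\bar\E'$. The induced torsor under $\sHom(B,A)$ is trivial by assumption. We may therefore choose local lifts that differ by automorphisms $1+t^k\xi$ with $\xi(B)\subseteq B$. Such automorphisms act trivially on the subquotient $\E/t^k\E$ of $\E'/t^{k+1}\E'$, so the isomorphisms induced on this subquotient glue.
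\end{proof}

\subsection{Hecke operators}
Let $x$ be a section of $C$ disjoint from $S$, and let $0<r<n$. Let $Z$ be the stack of pairs of bundles $\E'\subset\E$ whose underlying vector bundles have as quotient a locally free module $Q$ of rank $r$ on $x$. The projections $\pi$ and $\pi'$ to $\E$ and $\E'$ are Grassmannian bundles. If $V$ is the kernel of the map from the fibre of $\E$ at $x$ to $Q$, their relative tangent bundles are $\Hom(V,Q)$ and $\Hom(Q(-x),V)$. These are dual to each other once $\mathcal O(x)|_x$ is trivialized over $O$. We obtain an isomorphism of canonical bundles, defined over $O$,
\begin{equation}\label{eq:BD}
\omega_Z^{\otimes2}\simeq\pi^*\omega_\Bun\otimes\pi'^*\omega_\Bun.
\end{equation}
Hence the pull-backs of two half-densities multiply to a density on $Z(K)$. The \textit{Hecke operator} $H=H_x^r$ and its transpose $H^\dagger$ are defined on non-negative half-densities by
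\begin{equation}\label{eq:Hecke}
\int_X(Hf)\,h=\frac1c\int_{Z(K)}\pi'^*f\cdot\pi^*h=\int_Xf\,(H^\dagger h),
\end{equation}
where only pairs of stable bundles are used. Up to the positive constant $c$, these are the operators attached in~\cite{EFK1} to the minuscule coweights. The operators for the other coweights are products of them.

On functions on $\Omega$, let $(TF)(\E)$ be the mean of $F(\E')$ over the $O$-points of the fibre of $\pi$, for the Weil measure. Define $T^\dagger$ likewise using $\pi'$. Both operators preserve $\mathcal C(\Omega)$ and the level. They are transposes of each other for $\mu$, as one sees by counting points of $Z(O_k)$.

\begin{proposition}\label{pr:Hecke}
For a suitable choice of $c$, the following holds on non-negative functions and half-densities.
\begin{enumerate}
\item One has $HP=PT$ and $H^\dagger P=PT^\dagger$.
\item The operators $H^r_x$ commute with one another.
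\end{enumerate}
\end{proposition}
\begin{proof}
(i) The $K$-points of a Grassmannian are its $O$-points, and (\ref{eq:BD}) respects integral structures. For the right $c$, we thus have $(Hf)^\flat=Tf^\flat$ and $(H^\dagger f)^\flat=T^\dagger f^\flat$. Now transpose, using (\ref{eq:dual}).

(ii) Consider the two products of $H_x^r$ and $H_y^s$, evaluated at $E$. Both integrate over the same variety of subsheaves $E''\subset E$ in general position. This variety is a product of Grassmannians if $x\neq y$, and a bundle of affine spaces over a flag variety if $x=y$. Its invertible regular functions are constant, so the two integration kernels are proportional.

Fix a model $\E$ of $E$. Each $E''$ has a unique model $\E''$ that agrees with $\E$ away from $x$ and $y$. Both kernels send $E''\mapsto|\omega_{\E''}|^{1/2}$ to $|\omega_\E|^{1/2}$, since $T$ is a mean. Hence they are equal.
\end{proof}

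\section{Comparing the models of a bundle}\label{se:models}
\subsection{Square-integrability}
We encode a pair of models by its Rees module, a device used in~\cite{AHH} to study separatedness of moduli spaces, and count such modules with Lemma~\ref{le:deform}.

\begin{proposition}\label{pr:L2}
For $F\in\mathcal C(\Omega)$, the series $PF$ converges absolutely almost everywhere, and $PF\in\mathcal H$.
\end{proposition}
\begin{proof}
It suffices to take for $F$ the indicator function of $\Omega(E)$. Then $\|PF\|^2$ is the integral over $X$ of $\sum|\omega_\E|^{1/2}|\omega_{\E'}|^{1/2}$, where the sum runs over pairs of models whose special fibres are isomorphic to $E$. Scale each pair so that $\E'\subseteq\E$ and $\E'\not\subseteq t\E$. Let $\ell\geq0$ be minimal with $t^\ell\E\subseteq\E'$.

\smallskip\noindent\textit{The type of a pair.}
For $c\in\mathbf Z$, put
\[
M_c=\E'\cap t^c\E,\qquad G_c=M_c/(M_{c+1}+tM_{c-1}).
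\]
We call $G=\bigoplus G_c$ the type of the pair. It is concentrated in degrees $0,\ldots,\ell$. Multiplication by $t^{-c}$ embeds $A_c=M_c/M_{c+1}$ in $\bar\E$, and these subsheaves form an increasing filtration with quotients $G_c$. The subsheaves $B_c=M_c/tM_{c-1}$ of $\bar\E'$ form a decreasing filtration with the same quotients.

By our scaling, $G_0=A_0$ and $G_\ell=B_\ell$ are non-zero, and they are torsion-free. Therefore $0<\rk A_c<n$ for $0\leq c<\ell$, and Lemma~\ref{le:Euler} gives
\begin{equation}\label{eq:negative}
\sum_w|w|\,\chi_w=\sum_{c=0}^{\ell-1}\bigl(\langle A_c,\bar\E/A_c\rangle+\langle\bar\E/A_c,A_c\rangle\bigr)\leq-\delta\ell.
\end{equation}

As $\mathcal O_{\bar C}$-modules, $A_c$ and $B_{c+1}$ have degrees adding up to that of $E$. Both embed in $E$, so both degrees are bounded above, and hence below. Thus the $A_c$ range over a finite set of subsheaves of $E$, independent of the pair. It follows that $q^{\chi_0}/|\Aut G|$ is bounded. Moreover, for a given $\ell$, the number of types is bounded by a polynomial in $\ell$, because a type is determined by one of finitely many chains of subsheaves together with the positions of its jumps.

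\smallskip\noindent\textit{Pairs of a given type.}
Let $m'(G)$ be the integral over $X$ of $\sum|\omega_{\E'}|$, summed over the pairs of type $G$. Define $m(G)$ similarly with $|\omega_\E|$. We claim that
\begin{equation}\label{eq:mass}
m'(G)\leq q^{\chi_0+\sum_{w>0}w\chi_w}/|\Aut G|.
\end{equation}

Let $R=O[u,v]/(uv-t)$, with $\deg u=1$ and $\deg v=-1$. Then $M=\bigoplus M_c$ is a graded sheaf over $R$, where $u$ acts as multiplication by $t$ and $v$ as the inclusion. We have $M/(u,v)M=G$. The sequence $(v,u)$ is $M$-regular, because $u$ acts on $M/vM=\bigoplus A_c$ by the inclusions $A_c\subseteq A_{c+1}$.

Choose $k>\ell$ and $L=k+\ell$. By the local criterion for flatness, $M'=M/(u^k,v^L)M$ is flat over the finite local ring $R'=R/(u^k,v^L)$. Let $F^c$ be the image of $M_c$ in $\E'_k$. Then $M'_c=F^c/F^{c+L}$, where $F^c=\E'_k$ for $c\leq0$ and $F^c=0$ for $c\geq L$. Hence $M'$ and the filtered sheaf $(\E'_k,F^\bullet)$ determine each other and have the same automorphisms.

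For a given $\E'$, the filtration determines $\E$, since $F^\ell=t^\ell\E/t^k\E'$. By (\ref{eq:change}) and (\ref{eq:mu}), $m'(G)$ is therefore at most $q^{-kD}$ times the weighted number of graded $R'$-flat sheaves with closed fibre $G$.

The composition factors of $R'$ are given by the monomials $u^iv^j$ with $i<k$ and $j<L$. There are $k-w$ of them in degree $w$ if $0\leq w\leq\ell$, and $k$ if $-\ell\leq w<0$. Since $\chi_w=0$ for $|w|>\ell$ and $\sum_w\chi_w=-D$, Lemma~\ref{le:deform} evaluates the weighted number as
\[
q^{kD+\chi_0+\sum_{w>0}w\chi_w}/|\Aut G|.
\]
This proves (\ref{eq:mass}).

\smallskip\noindent\textit{Conclusion.}
Replacing $(\E,\E')$ by $(\E',t^\ell\E)$ reverses the grading of $G$. So $m(G)$ satisfies (\ref{eq:mass}) with $\chi_{-w}$ in place of $\chi_w$. By the Cauchy--Schwarz inequality and (\ref{eq:negative}), the contribution of $G$ to $\|PF\|^2$ is at most
\[
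\sqrt{m(G)\,m'(G)}\leq q^{\chi_0-\delta\ell/2}/|\Aut G|.
\]
The sum over all types converges.
\end{proof}

\subsection{Removing the very unstable models}\label{ss:Langton}
Let $\mathfrak U\subset\Bun$ be the open substack on which the largest and smallest Harder--Narasimhan slopes of the underlying vector bundle differ by at most $(n-1)\delta$. It is of finite type. Let $\Omega_0$ and $\Omega_*$ be the sets of those $\E\in\Omega$ whose special fibre, respectively generic fibre, lies in $\mathfrak U$. The set $\Omega_0$ is compact and open, and $\Omega_0\subseteq\Omega_*$.

We call a family in $\mathcal C(\Omega)$ \textit{regular} if it is uniformly bounded, is supported in a fixed compact set, and is equicontinuous at every point of $\Omega_*$. By Ascoli's theorem, a regular family supported in $\Omega_0$ is relatively compact for the uniform norm.

\begin{proposition}\label{pr:reduce}
There is a positive linear map $\Lambda:\mathcal C(\Omega)\to\mathcal C(\Omega_0)$ such that
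\begin{enumerate}
\item $P\Lambda=P$;
\item $\Lambda$ sends functions of level $k$ to functions of level $k$;
\item $\Lambda$ sends regular families to regular families.
\end{enumerate}
\end{proposition}
\begin{proof}
We define $\Lambda$ on each space $\mathcal C(\Omega(E))$, by induction on $\dim\End E$. If $E$ lies in $\mathfrak U$, we take the identity.

Otherwise two consecutive slopes of the underlying vector bundle differ by more than $\delta$. Let $A$ be the step of the Harder--Narasimhan filtration above such a gap, with the induced flags, and put $B=E/A$. Then $\Hom(A,B)=0$. The sheaf $\sHom(B,A)$ contains, with torsion quotient, all morphisms of the underlying vector bundles that vanish along $S$. Since the gap exceeds $2g-2+m$, Serre duality gives $\Ext^1(B,A)=0$. In particular $E\simeq A\oplus B$.

For $F\in\mathcal C(\Omega(E))$, put
\[
(LF)(\E')=q^{(\langle A,B\rangle-\langle B,A\rangle)/2}\sum_{B'}F(\E'[B']),
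\]
where $B'$ runs over the subsheaves of $\bar\E'$ such that $B'\simeq B$ and $\bar\E'/B'\simeq A$. Each $\E'[B']$ lies in $\Omega(E)$, because $\Ext^1(B,A)=0$. By Proposition~\ref{pr:Hall}~(i), each model in $\Omega(E)$ of a stable bundle comes from exactly one pair $(\E',B')$, up to scaling. Lemma~\ref{le:modif}~(i) thus shows that $PLF=PF$.

By Lemma~\ref{le:modif}~(ii), the operator $L$ preserves the level, and $\E'[B']$ depends continuously on $\E'$. As $\E'[B']$ and $\E'$ have the same generic fibre, $L$ also preserves regular families.

Write $LF=L'F+L''F$, where $L'F$ is the restriction to $\Omega(E)$. By Proposition~\ref{pr:Hall}~(ii), the function $L''F$ is supported on finitely many sets $\Omega(E')$ with $\dim\End E'<\dim\End E$. On these, $\Lambda$ is already defined, and it is bounded because it is positive. Proposition~\ref{pr:Hall}~(iii) and Lemma~\ref{le:Euler} bound the uniform norm of $L'$:
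\begin{equation}\label{eq:contract}
\|L'\|\leq q^{\langle B,A\rangle}\,q^{(\langle A,B\rangle-\langle B,A\rangle)/2}
=q^{(\langle A,B\rangle+\langle B,A\rangle)/2}\leq q^{-\delta/2}<1.
\end{equation}
We may therefore set $\Lambda F=\sum_{j\geq0}\Lambda L''(L')^jF$. This series converges uniformly on bounded families, so positivity, (ii) and (iii) pass to the sum. Finally,
\[
PF=\sum_{j<h}P\Lambda L''(L')^jF+P(L')^hF.
\]
By (\ref{eq:contract}) and Proposition~\ref{pr:L2}, the right-hand side tends to $P\Lambda F$ in $\mathcal H$.
\end{proof}

\begin{remark}
On the projective line without marked points, the Hall number $q^{a-b+1}$ of~\cite{BaKa} makes the constant in (\ref{eq:contract}) equal to $q$. In rank two, each marked point divides this constant by $q^{1/2}$, so the series converges from three points on.
\end{remark}

\section{The spectrum of the Hecke operators}\label{se:spectrum}
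\subsection{Statement of the result}
Let $\mathcal S_k$ be the image under $P$ of the compactly supported functions of level $k$, and let $\mathcal S$ be the union of the $\mathcal S_k$. Since every bundle on $C_K$ has a model, a partition of unity shows that $\mathcal S$ is the image, in the half-densities on $X$, of the Schwartz space of~\cite{BK}.

The compact group $J=\Pic^0(C)(O)$ acts on $\Omega$ and $X$ by tensor product, and this action commutes with all our Hecke operators and with $P$. Let $\Pi$ denote the mean over $J$. The space $\mathcal H^J=\Pi\mathcal H$ corresponds to the $\PGL_n$-bundles that come from vector bundles.

\begin{theorem}\label{th:main}
Let $x$ range over the sections of $C$ disjoint from $S$, and let $0<r<n$.
\begin{enumerate}
\item Each $\mathcal S_k$ is a finite-dimensional subspace of $\mathcal H$, and $\mathcal S$ is dense in $\mathcal H$.
\item The $H^r_x$ are commuting bounded operators on $\mathcal H$ and preserve each $\mathcal S_k$. On $\mathcal H^J$, the adjoint of $H^r_x$ is $H^{n-r}_x$, and there is an orthonormal basis of joint eigenvectors belonging to $\mathcal S$.
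\item If $n\neq0$ in $K$, then each $H_x^r$ is compact on $\mathcal H^J$, and its eigenvectors with non-zero eigenvalue belong to $\mathcal S$.
\end{enumerate}
\end{theorem}

\subsection{A smoothing property}
In this subsection we fix $x$ and $r$ and assume that $n\neq0$ in $K$. For $N\geq1$ and a bundle $E$, let $W_E$ be the scheme parametrizing a line bundle $\mathcal L$ of degree zero and a chain
\[
E=E^0\subset E^1\supset E^2\subset\cdots\supset E^{2N}
\]
in which consecutive terms form a point of $Z$. It is the product of $\Pic^0$ with a tower of Grassmannian bundles. It maps to $\Bun$ by $\mathcal L\otimes E^{2N}$. Put $T_N=\Pi(T^\dagger T)^N$. Then $(T_NF)(\E)$ is the mean of $F$ over $W_\E(O)$.

\begin{lemma}\label{le:smooth}
There is an $N$ such that $W_E\to\Bun$ is smooth on a dense open subset, for every bundle $E$ in $\mathfrak U$ over an extension of $K$.
\end{lemma}
\begin{proof}
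We may assume that the field is algebraically closed. Since $W_E$ is irreducible, it is enough to find one point at which the morphism is smooth.

By Serre duality, a cotangent vector at $\mathcal L\otimes E^{2N}$ is a Higgs field $\Phi$ on $E^{2N}$, that is, a section of $(\sEnd E^{2N})^\vee\otimes\omega_C$. It annihilates the tangent space of $\Pic^0$ if and only if its trace is zero. Up to a twist by $\mathcal O(x)$, each step of the chain replaces a bundle by the inverse image of a subspace of its fibre at $x$. The field $\Phi$ annihilates the variations of the last step if and only if it is regular on $E^{2N-1}$. In that case, the cotangent vectors defined by $\Phi$ at $E^{2N}$ and $E^{2N-1}$ have the same pull-back to $Z$. By descending induction, the morphism is smooth at a given point if and only if no non-zero traceless Higgs field is regular on all the $E^i$.

Suppose that a chain has been chosen and that such a field $\Phi$ exists. It is not scalar, since $n\neq0$. In a local coordinate $z$ at $x$, write it on the last bundle as $\lambda+z^e\Phi_1$, with $\lambda$ scalar, $e\geq0$ and $\Phi_1(x)$ not scalar. Extend the chain using a subspace not preserved by $\Phi_1(x)$. On the new bundle, $z\Phi_1$ is regular, with a non-zero nilpotent value at $x$. Thus $e$ drops by one if $e>0$, and $\Phi$ acquires a pole if $e=0$.

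After finitely many steps, the dimension of the space of such fields has decreased. Hence each $E$ satisfies the assertion for $N$ large. The bundles that satisfy it form an open substack that increases with $N$, and $\mathfrak U_K$ is noetherian, so one $N$ works for all.
\end{proof}

\begin{lemma}\label{le:equi}
For this $N$, the image under $T_N$ of the unit ball of $\mathcal C(\Omega_0)$ is a regular family.
\end{lemma}
\begin{proof}
Only equicontinuity needs a proof. Represent a point of $\Omega_*$ by $y_0\in Y(O)$, for a chart $Y$. The map $Y(O)\to\Omega$ is open, so we may work on $Y(O)$. Let $W\to Y$ be the smooth projective family of the schemes $W_y$. By Lemma~\ref{le:smooth}, the morphism $W_{y_0,K}\to\Bun_K$ is smooth at almost every $w\in W_{y_0}(O)$.

Near such a point $w$, lift $W\to\Bun$ to a morphism $\psi$ with values in a chart $Y'$, acted on by $\GL_\nu$. Choose relative coordinates $b$ on $W(O)$, ranging over a ball $\mathfrak b$, in which the measure on the fibres is a fixed Haar measure. The analytic map $(b,\gamma)\mapsto\gamma\,\psi(y_0,b)$, with $\gamma\in\GL_\nu(O)$, is a submersion near $(w,1)$. After shrinking $\mathfrak b$, the implicit function theorem gives analytic maps $\beta$ and $\gamma$, defined for $y$ near $y_0$, such that
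\[
\gamma(y,b)\,\psi(y,\beta(y,b))=\psi(y_0,b),\qquad\beta(y_0,b)=b,\qquad\gamma(y_0,b)=1.
\]
For $y$ close enough to $y_0$, the map $\beta(y,\cdot)$ is an isometry of $\mathfrak b$ onto itself. The contributions of $\mathfrak b$ to $(T_NF)(y)$ and $(T_NF)(y_0)$ are then equal, for every $F$.

Given $\varepsilon>0$, finitely many disjoint balls of this kind cover all but a proportion $\varepsilon$ of $W_{y_0}(O)$. So $|(T_NF)(y)-(T_NF)(y_0)|\leq2\varepsilon\|F\|_\infty$ on a neighbourhood of $y_0$ that does not depend on $F$.
\end{proof}

\subsection{Proof of Theorem~\ref{th:main}}
(i) Let $V_k$ be the finite-dimensional space of functions of level $k$ on $\Omega_0$. Propositions~\ref{pr:L2} and~\ref{pr:reduce} show that $\mathcal S_k=PV_k\subseteq\mathcal H$.

If $f\in\mathcal H$, then $f^\flat$ is locally integrable, by (\ref{eq:dual}) and Proposition~\ref{pr:L2}. If moreover $f$ is orthogonal to $\mathcal S$, then $f^\flat$ has integral zero on every compact open set. Hence $f^\flat=0$, and $f=0$.

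\smallskip
(ii) Let $\mathbf 1$ be the indicator function of $\Omega_0$, and put $\varphi=P\mathbf 1$. For non-negative $F\in\mathcal C(\Omega)$, Proposition~\ref{pr:reduce} gives
\[
PF=P\Lambda F\leq\|\Lambda F\|_\infty\,\varphi.
\]
As every bundle has a model, it follows that $\varphi>0$ almost everywhere. Taking $F=T\mathbf 1$ and $F=T^\dagger\mathbf 1$, and using Proposition~\ref{pr:Hecke}, we also find a constant $\kappa$ with $H\varphi\leq\kappa\varphi$ and $H^\dagger\varphi\leq\kappa\varphi$.

We now apply Schur's test. Both marginals of the measure $c^{-1}\pi'^*\varphi\cdot\pi^*\varphi$ on $Z(K)$ are at most $\kappa\varphi^2$. The Cauchy--Schwarz inequality, applied to $f/\varphi$ and $h/\varphi$, then bounds (\ref{eq:Hecke}) by $\kappa\|f\|\|h\|$. So $H$ is bounded, with adjoint $H^\dagger$.

By Proposition~\ref{pr:Hecke}, the $H_x^r$ commute and preserve each $\mathcal S_k$. The operator $(H^r_x)^\dagger$ differs from $H_x^{n-r}$ by the twist by $\mathcal O(x)$, which acts trivially on $\mathcal H^J$. On $\mathcal H^J$ we thus have a commuting family of normal operators, stable under adjunction. It preserves the finite-dimensional spaces $\Pi\mathcal S_k\subseteq\mathcal S_k$, whose union is dense. We diagonalize it on the orthogonal complement of each of these spaces in the next.

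\smallskip
(iii) By Lemma~\ref{le:equi} and Proposition~\ref{pr:reduce}~(iii), the operator $\Lambda T_N$ is compact on the Banach space $\mathcal C(\Omega_0)$. For each $\varepsilon>0$, its eigenvalues of modulus at least $\varepsilon$ therefore have a finite total algebraic multiplicity $d(\varepsilon)$. This operator preserves each $V_k$, and
\[
P\,\Lambda T_N=\Pi(H^\dagger H)^NP.
\]
Since $P:V_k\to\mathcal S_k$ is surjective, $\Pi(H^\dagger H)^N$ has at most $d(\varepsilon)$ eigenvalues of modulus at least $\varepsilon$ on $\mathcal S_k$, counted with multiplicity, whatever $k$ is.

Hence the eigenvalues of $H$ on the basis found in (ii) tend to zero, and $H$ is compact on $\mathcal H^J$. An eigenspace for a non-zero eigenvalue is spanned by finitely many vectors of this basis, so it is contained in $\mathcal S$.\qed

\subsection{Concluding remarks}\label{ss:remarks}
The last step transfers compactness from a uniform norm to a Hilbert norm, in the spirit of Lax's theorem on symmetrizable operators~\cite{Lax}. The map $\Lambda$ is needed because repeated Hecke modifications leave every bounded family of models.

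The conjectures of \cite{EFK1} and \cite{BK} are more general than Theorem~\ref{th:main} in the following respects.
\begin{itemize}
\item They concern all semisimple groups, and that of~\cite{EFK1} includes archimedean fields.
\item They allow the curve to have bad reduction, and the points $x,p_1,\ldots,p_m$ to collide modulo $t$. For $\PGL_2$ on the projective line, this generality is reached in~\cite{EFK2}.
\item They include $\PGL_n$-bundles with non-trivial Brauer class. There are no such bundles on the marked projective line.
\item The conjecture of~\cite{EFK1} also predicts that the Hecke operators have no common kernel, and that of~\cite{BK} contains assertions of pointwise convergence and smoothness. We do not address these.
\end{itemize}
For bad reduction, the natural next step is to find analogues of Lemmas~\ref{le:Euler} and~\ref{le:deform} on a nodal special fibre.

\end{document}
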